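\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\K}{\mathcal K}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Kasparov theory is compactly assembled}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a second countable locally compact group. We show that every object of Kasparov's category $KK^G$ is the homotopy colimit of a sequence of compact morphisms. For countable $G$ it follows that the stable $\infty$-category underlying $KK^G$ is compactly assembled. Bunke and D\"unzinger left this open, also for the trivial group. As a consequence, $KL$-equivalence implies $KK$-equivalence for all separable $C^*$-algebras. We also show that equivariant $E$-theory is not compactly generated for a class of groups which includes $SL_n(\mathbb Z)$, $n\geq 4$.
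\end{abstract}

\maketitle

\section{Introduction}

Bivariant $K$-theory takes direct sums in the first variable to products, but it does not respect direct sums in the second. The algebras $P$ for which $KK(P,-)$ does respect them are called compact. They generate the bootstrap class, and it is not known whether they generate everything. For many purposes it is enough to have a good supply of compact \emph{morphisms}. A category in which all objects are built from these is called compactly assembled, and its completion is then dualizable, so that the continuous $K$-theory of Efimov, \cite{Ef}, applies to it.

Bunke and D\"unzinger proved in \cite{BD} that equivariant $E$-theory is compactly assembled. Their proof rests on Blackadar's shape systems, \cite{Bl}, and on the fact that $E$-theory preserves inductive limits. Kasparov theory does not preserve them, and they record that the corresponding statement for $KK^G$ is not known. The main result of this paper is that it is true for every countable group. Its form for the triangulated category holds for all second countable locally compact groups.

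The proof has a parallel in the work of Manuilov and Thomsen, \cite{MT}. They showed that an extension should be regarded as trivial as soon as it is \emph{asymptotically split}, that is, as soon as it has sections whose multiplicative defects tend to zero. Now an extension by a direct sum splits asymptotically in this sense as we discard more and more of the summands. Instead of dividing out such extensions, as is done in \cite{MT}, we replace the quotient by algebras over which the asymptotic splitting becomes an honest one. These are obtained by imposing Blackadar's softened relations on the universal algebra of a completely positive contraction, cf.\ \cite{Cu}. Complete positivity is what makes their limit a homotopy colimit in $KK^G$. It plays a similar role in the description of $KK$-theory by asymptotic homomorphisms, \cite{HLT}.

The result has consequences which make no mention of higher categories. We show that the closure of zero in $KK^G$ is an ideal of square zero, so that a class which is invertible in $KL^G$ is invertible in $KK^G$. Dadarlat proved that $KL$-equivalent separable \emph{nuclear} algebras are $KK$-equivalent, \cite{D}, and Carri\'on and Schafhauser proved the analogue for $E$-theory, \cite{CS}. We also obtain a Milnor sequence for $KK^G$. Such sequences were found by Willett and Yu for $KK$-theory without a group, \cite{WY}, and by Carri\'on for $E$-theory, \cite{Ca}.

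It is natural to ask whether compact morphisms can be replaced by compact objects. In \cite{BD} the expectation is expressed that this is impossible in equivariant $E$-theory. We confirm this in the last section, for groups with suitable Kazhdan subgroups, by the contraction of a cone in many small steps, which resembles a device in \cite{MT}. We do not decide whether $KK^G$, or $E$-theory without a group, is compactly generated.

\section{A completely positive substitute for shape systems}

Let $G$ be a second countable locally compact group. A \emph{$G$-algebra} is a separable $C^*$-algebra with a pointwise norm-continuous action of $G$. Homomorphisms between $G$-algebras are equivariant $*$-homomorphisms, and a \emph{cp-map} is an equivariant completely positive contraction. An extension is \emph{semisplit} when the quotient map has a section which is a cp-map. Put $\mathcal H=L^2(G)\otimes l_2$ and $\K_G=\K(\mathcal H)$.

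The category $KK^G$ is triangulated, and $c_0$-direct sums are coproducts in it, \cite{K}, \cite{MN}. We write the Kasparov product as composition, from right to left, and denote the suspension functor by $\Sigma$. The inclusions of $\mathbb C$ and of $\K_G$ as corners in $\K(\mathbb C\oplus\mathcal H)$ are $KK^G$-equivalences, and we use them to identify $B\otimes\K_G$ with $B$. We shall need the following known facts.

\begin{enumerate}
\item[(K1)] A semisplit extension of $X$ by $J$ has a class in $KK^G_1(X,J)$. The class is natural in both variables, and it is zero when the extension is split by a homomorphism. See \cite{Th}, \cite{MN}.
\item[(K2)] If $X=X_0\otimes \K_G$, every element of $KK^G_1(X,B)$ is the class of a semisplit extension of $X$ by $B\otimes\K_G$. See \cite{Th}, \cite{Me}.
\item[(K3)] Let $A$ be the inductive limit of $G$-algebras $A_1\to A_2\to\cdots$, with canonical maps $\pi_n:A_n\to A$. Assume that there are cp-maps $\iota_n:A\to A_n$ with $\pi_n\iota_n=\id_A$. Then $A$ is the homotopy colimit of the sequence. That is, with $D=\bigoplus_nA_n$ there is an exact triangle
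\begin{equation}\label{tri}
D\xrightarrow{\ 1-S\ }D\xrightarrow{\ (\pi_n)\ }A\xrightarrow{\ \partial\ }\Sigma D,
\end{equation}
where $S$ is given by the connecting maps. See Section 2.4 of \cite{MN}.
\end{enumerate}

The reason for (K2) is that the operator $F$ of a Kasparov module $\mathcal E$ for $X_0$ gives an invariant operator on $L^2(G,\mathcal E)$, namely multiplication by $g\mapsto g\cdot F$. The associated Toeplitz extension therefore has an equivariant section.

For $G$-algebras $B_1,B_2,\dots$ the group $\bigoplus_mKK^G(P,B_m)$ is a subgroup of $KK^G(P,\bigoplus_mB_m)$. A morphism $f\in KK^G(P,A)$ is called \emph{compact} when $xf$ lies in this subgroup for all sequences $(B_m)$ and all $x\in KK^G(A,\bigoplus_mB_m)$. By Bott periodicity we may equally well test with odd classes $x$.

The compact morphisms form a two-sided ideal. An object is compact when its identity morphism is.

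Fix a $G$-algebra $A$. Let $\iota$ be the direct sum of all completely positive contractions from $A$ to the bounded operators on $l_2$, and let $T(A)$ be the $C^*$-algebra generated by $\iota(A)$. It is separable, and every completely positive contraction out of $A$ factors uniquely as $\iota$ followed by a $*$-homomorphism. Hence $g\cdot\iota(a)=\iota(g\cdot a)$ defines an action which makes $T(A)$ a $G$-algebra.

Choose finite sets $F_1\subseteq F_2\subseteq\cdots$ with dense union in $A$. For a linear map $\varphi$ from $A$ to a $C^*$-algebra put
$$
d_n(\varphi)=\max_{a,b\in F_n}\|\varphi(ab)-\varphi(a)\varphi(b)\|.
$$
Let $I_n\subseteq T(A)$ be the smallest $G$-invariant closed ideal which contains the elements
$$
\bigl(|\iota(ab)-\iota(a)\iota(b)|-\tfrac1n\bigr)_+,\qquad a,b\in F_n .
$$
Set $A_n=T(A)/I_n$, and let $\iota_n:A\to A_n$ be the cp-map induced by $\iota$. Then $d_n(\iota_n)\leq\frac1n$, and $A_n$ has the following universal property.

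\begin{enumerate}
\item[(U)] For every cp-map $\varphi:A\to B$ with $d_n(\varphi)\leq\frac1n$ there is a unique homomorphism $\psi:A_n\to B$ such that $\psi\iota_n=\varphi$.
\end{enumerate}

In particular there are surjective homomorphisms $\pi_{m,n}:A_n\to A_m$, $m\geq n$, and $\pi_n:A_n\to A$, determined by $\pi_{m,n}\iota_n=\iota_m$ and $\pi_n\iota_n=\id_A$.

\begin{lemma}\label{limit}
$A$ is the inductive limit of the $A_n$'s. It is also the homotopy colimit in $KK^G$ of every subsequence.
\end{lemma}

\begin{proof}
Let $\iota_\infty:A\to\varinjlim A_n$ be the map induced by the $\iota_n$'s. It is multiplicative on $\bigcup_nF_n$, and hence it is a homomorphism. It is surjective because its range generates the limit. It is injective because the $\pi_n$'s induce a left inverse. The second statement follows from (K3).
\end{proof}

The algebras $A_n$ are not of the form required in (K2). The next lemma makes up for this.

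\begin{lemma}\label{stable}
Assume that $A=A_0\otimes\K_G$. For every $n$ there are an $m\geq n$ and a homomorphism $j:A_n\to A_m\otimes\K_G$ whose class in $KK^G(A_n,A_m)$ is that of $\pi_{m,n}$.
\end{lemma}

\begin{proof}
Put $\widehat\K=\K(\mathbb C\oplus\mathcal H)$, and let $e\in\widehat\K$ be the projection onto $\mathbb C$. There are two equivariant isometries
$$
v_0,v_1:\mathcal H\to\mathcal H\otimes(\mathbb C\oplus\mathcal H)
$$
with orthogonal ranges. The first is $\xi\mapsto\xi\otimes1$. The second is a unitary onto $\mathcal H\otimes\mathcal H$, which exists by Fell's absorption principle. The isometries $v_t=\sqrt{1-t}\,v_0+\sqrt t\,v_1$ define a homomorphism
$$
h:A\to C[0,1]\otimes A\otimes\widehat\K,\qquad h_t=\id_{A_0}\otimes\Ad v_t,
$$
such that $h_0(a)=a\otimes e$ and $h_1(A)\subseteq A\otimes\K_G$.

Consider the cp-maps
$$
\varphi_m=(\id\otimes\iota_m\otimes\id)\circ h:A\to C[0,1]\otimes A_m\otimes\widehat\K .
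$$
They are compatible with the connecting maps. The inductive limit of their targets is $C[0,1]\otimes A\otimes\widehat\K$, and there they induce the homomorphism $h$. Hence $\lim_m d_n(\varphi_m)=0$.

For large $m\geq n$ it follows from (U) that $\varphi_m=H\iota_n$ for a homomorphism $H$ on $A_n$. Since $\iota_n(A)$ generates $A_n$, we have $H_0=\pi_{m,n}(\cdot)\otimes e$ and $H_1(A_n)\subseteq A_m\otimes\K_G$. Set $j=H_1$.
\end{proof}

\section{Turning asymptotic splittings into splittings}

\begin{lemma}\label{split}
Let $0\to J\to E\to X\to0$ be a semisplit extension. Let $J_1\subseteq J_2\subseteq\cdots$ be $G$-invariant closed ideals with dense union in $J$, and let $j:A_{n+1}\to X$ be a homomorphism. For all large $r$ the homomorphism $j\pi_{n+1,n}:A_n\to X$ lifts to a homomorphism $A_n\to E/J_r$.
\end{lemma}

\begin{proof}
Let $\sigma:X\to E$ be a section which is a cp-map, and let $\sigma_r:X\to E/J_r$ be the section it induces. Since $\sigma(xy)-\sigma(x)\sigma(y)\in J$, we have
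\begin{equation}\label{as}
\lim_{r\to\infty}\|\sigma_r(xy)-\sigma_r(x)\sigma_r(y)\|=0,\qquad x,y\in X .
\end{equation}
Thus the $\sigma_r$'s form an asymptotic splitting.

Put $\varphi_r=\sigma_rj\iota_{n+1}$. For $a,b\in F_n$, set $x=j\iota_{n+1}(a)$ and $y=j\iota_{n+1}(b)$. Then
\begin{align*}
\varphi_r(ab)-\varphi_r(a)\varphi_r(b)
={}&\sigma_rj\bigl(\iota_{n+1}(ab)-\iota_{n+1}(a)\iota_{n+1}(b)\bigr)\\
&+\sigma_r(xy)-\sigma_r(x)\sigma_r(y).
\end{align*}
The first term has norm at most $\frac1{n+1}$. By \eqref{as} we therefore have $d_n(\varphi_r)\leq\frac1n$ for all large $r$, and (U) gives a homomorphism $\psi:A_n\to E/J_r$ with $\psi\iota_n=\varphi_r$. The composition of $\psi$ with the map onto $X$ agrees with $j\pi_{n+1,n}$ on $\iota_n(A)$, and hence on $A_n$.
\end{proof}

\begin{lemma}\label{compact}
Assume that $A=A_0\otimes\K_G$. For every $n$ there is an $m>n$ such that $\pi_{m,n}$ is compact in $KK^G$.
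\end{lemma}

\begin{proof}
By Lemma \ref{stable} there are an $m\geq n+1$ and a homomorphism $j$ from $A_{n+1}$ to $X=A_m\otimes\K_G$ which represents $\pi_{m,n+1}$. It suffices to show that $f=j\pi_{n+1,n}$ is compact.

Let $x\in KK^G_1(X,\bigoplus_kB_k)$. By (K2), $x$ is the class of a semisplit extension $E$ of $X$ by $J=\bigoplus_k(B_k\otimes\K_G)$. Put $J_r=\bigoplus_{k\leq r}(B_k\otimes\K_G)$. According to Lemma \ref{split} there is an $r$ such that the pull-back along $f$ of
$$
0\to J/J_r\to E/J_r\to X\to0
$$
is split. It follows from (K1) that the image of $xf$ in $KK_1^G(A_n,J/J_r)$ is zero. Since $J=J_r\oplus J/J_r$, this means that $xf\in\bigoplus_{k\leq r}KK^G_1(A_n,B_k)$.
\end{proof}

\section{The main results}

\begin{thm}\label{MAIN}
Let $G$ be a second countable locally compact group and $A$ a $G$-algebra. There is an inductive system $A_1\to A_2\to\cdots$ of $G$-algebras such that every connecting map is compact in $KK^G$, and such that $A$ is its homotopy colimit in $KK^G$.
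\end{thm}

\begin{proof}
Apply the construction of Section 2 to $A\otimes\K_G$, which is $KK^G$-equivalent to $A$. By Lemma \ref{compact} there is a subsequence with compact connecting maps. Its homotopy colimit is $A$ by Lemma \ref{limit}.
\end{proof}

From now on $(A_n)$ denotes a system as in Theorem \ref{MAIN}, and we use the notation of \eqref{tri}. Note that each $\pi_n=\pi_{n+1}\pi_{n+1,n}$ is compact.

When $G$ is countable, $KK^G$ is the homotopy category of a stable $\infty$-category $\mathrm{KK}^G_{\mathrm{sep}}$ with countable colimits, \cite{BEL}. Following \cite{BD}, such a category is \emph{compactly assembled} when the colimit functor, defined on its countable ind-objects, has a left adjoint.

\begin{thm}\label{MAIN2}
$\mathrm{KK}^G_{\mathrm{sep}}$ is compactly assembled for every countable group $G$.
\end{thm}

\begin{proof}
The left adjoint can be constructed one object at a time. We claim that its value at $A$ is the ind-object $(A_n)$. By Theorem \ref{MAIN} there is an equivalence $\colim_nA_n\simeq A$. Every countable ind-object is represented by a sequence $Y_1\to Y_2\to\cdots$, say with colimit $Y$. We must therefore show that the map of spectra
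$$
\lim_n\colim_m\map(A_n,Y_m)\to\lim_n\map(A_n,Y)\simeq\map(A,Y)
$$
is an equivalence. Let $C(X)$ be the cofibre of $\colim_m\map(X,Y_m)\to\map(X,Y)$. The assertion is that $\lim_nC(A_n)\simeq0$.

Let $R(X)$ be the cofibre of $\bigoplus_m\map(X,Y_m)\to\map(X,\bigoplus_mY_m)$. Its homotopy groups are
$$
KK^G_*\Bigl(X,\bigoplus_mY_m\Bigr)\Big/\bigoplus_mKK^G_*(X,Y_m),
$$
so a compact morphism induces the zero map on them. A sequential colimit is the cofibre of the identity minus the shift on the direct sum. Hence there is a cofibre sequence
$$
R(X)\to R(X)\to C(X)
$$
which is natural in $X$. By its long exact sequence, the composition of two compact morphisms induces the zero map on the homotopy groups of $C$. Both $\varprojlim$ and $\varprojlim^1$ of the homotopy groups of the tower $C(A_n)$ are therefore zero, and so is its limit.
\end{proof}

As explained in \cite{BD}, it is equivalent to say that the presentable category $\mathrm{Ind}_{\aleph_1}(\mathrm{KK}^G_{\mathrm{sep}})$ is dualizable.

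We return to locally compact groups. Call a sequence $(x_k)$ in $KK^G(A,B)$ \emph{null} when there is an element of $KK^G(A,c_0\otimes B)$ whose $k$'th coordinate is $x_k$ for all $k$. Let $\mathcal Z(A,B)$ consist of the $x$ for which the constant sequence $x,x,\dots$ is null. These subgroups form a two-sided ideal, and we set
$$
KL^G(A,B)=KK^G(A,B)/\mathcal Z(A,B).
$$
When $G$ is trivial, Pimsner's description of the topology of $KK(A,B)$, proved in \cite{D}, says that the null sequences are those which converge to zero. Then $\mathcal Z(A,B)$ is the closure of zero and $KL$ is the group studied in \cite{D}.

The next proof uses the standard technique for phantom maps, cf.\ \cite{Ch} and \cite{BD}.

\begin{thm}\label{MAIN3}
Let $A$, $B$ and $C$ be $G$-algebras.
\begin{enumerate}
\item[1)] A sequence $(x_k)$ in $KK^G(A,B)$ is null if and only if, for each $n$, we have $x_k\pi_n=0$ for all but finitely many $k$.
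\item[2)] There are isomorphisms
$$
KL^G(A,B)\simeq\varprojlim KK^G(A_n,B),\qquad
\mathcal Z(A,B)\simeq{\varprojlim}^1KK^G_1(A_n,B).
$$
\item[3)] If $x\in\mathcal Z(A,B)$ and $y\in\mathcal Z(B,C)$, then $yx=0$.
\end{enumerate}
\end{thm}

\begin{proof}
1) The condition is necessary because $\pi_n$ is compact. Assume that it holds. The finitely supported families $(x_k\pi_n)_k$ define elements $z_n\in KK^G(A_n,c_0\otimes B)$ with $z_{n+1}\pi_{n+1,n}=z_n$. By \eqref{tri} there is a $z\in KK^G(A,c_0\otimes B)$ with $z\pi_n=z_n$ for all $n$.

Let $z^k$ be the $k$'th coordinate of $z$. Then $(x_k-z^k)\pi_n=0$ for all $n$, and so $x_k-z^k=u^k\partial$ for some
$$
u^k=(u^k_n)_n\in KK^G(\Sigma D,B)=\prod_nKK^G(\Sigma A_n,B).
$$
We may subtract $v(1-S)$ from $u^k$ without changing $u^k\partial$. Take $v_n=0$ for $n\geq k$, and define $v_n=u^k_n+v_{n+1}\pi_{n+1,n}$ by descending recursion for $n<k$. After this change, $u^k_n=0$ whenever $n<k$.

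For each $n$ the family $(u^k_n)_k$ is now finitely supported. Hence there is a $u\in KK^G(\Sigma D,c_0\otimes B)$ with coordinates $u^k$. The element $z+u\partial$ has coordinates $x_k$.

2) By 1), $\mathcal Z(A,B)$ is the kernel of $KK^G(A,B)\to\prod_nKK^G(A_n,B)$. Both isomorphisms follow by applying $KK^G(-,B)$ to \eqref{tri}.

3) Observe first that $yf=0$ for every compact morphism $f$ into $B$, since the constant sequence $yf,yf,\dots$ must be finitely supported. By 1) we can write $x=u\partial$. Since $(1-S)\partial=0$, we also have $x=uS\partial$. The components $u_{n+1}\pi_{n+1,n}$ of $uS$ are compact. Hence $yuS=0$, and $yx=0$.
\end{proof}

\begin{cor}
An element of $KK^G(A,B)$ is invertible if and only if its image in $KL^G(A,B)$ is invertible. In particular, two separable $C^*$-algebras which are $KL$-equivalent are $KK$-equivalent.
\end{cor}

\begin{proof}
If $y$ is an inverse of $x$ modulo $\mathcal Z$, then $yx=1+d$ and $xy=1+d'$, where $d^2=0$ and $d'^2=0$ by Theorem \ref{MAIN3}. Thus $yx$ and $xy$ are invertible, and so is $x$.
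\end{proof}

\section{Compact objects in $E$-theory}

In this section $G$ is countable. From \cite{GHT} we use the following properties of the category $E^G$. Every extension gives long exact sequences, the maximal tensor product is a bifunctor, and direct sums are coproducts. The algebra $\K=\K(l_2(G))$, with the action given by the regular representation $\lambda$, is isomorphic to $\mathbb C$. Finally, for a subgroup $H$, the functor $K_0(-\rtimes H)$ of the full crossed product factors through $E^G$. Compact objects are defined as in Section 2.

Let $\Omega$ be the space of functions $\omega:G^3\to\mathbb R$ such that
\begin{equation}\label{coc}
\omega(b,c,d)-\omega(a,c,d)+\omega(a,b,d)-\omega(a,b,c)=0 ,
\end{equation}
with the topology of pointwise convergence. The group $G$ acts on $\Omega$ by left translation. Define unitaries on $l_2(G)$ by
$$
U_g(\omega)\delta_x=e^{i\omega(1,g,gx)}\delta_{gx}.
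$$
By \eqref{coc} we have $U_g(\omega)U_h(g^{-1}\omega)=e^{i\omega(1,g,gh)}U_{gh}(\omega)$.

A \emph{base} is a second countable locally compact $G$-space $Y$ with a continuous equivariant map $y\mapsto\omega_y\in\Omega$, which we call its \emph{twist}. Let $\K(Y)$ be the algebra $C_0(Y,\K(l_2(G)))$ with the action
$$
(g\cdot f)(y)=U_g(\omega_y)f(g^{-1}y)U_g(\omega_y)^* .
$$
A proper equivariant map of bases which preserves the twists induces a homomorphism in the opposite direction. A product of bases is given the sum of the twists.

\begin{lemma}\label{product}
For bases $Y_0,\dots,Y_k$ there is an isomorphism
$$
\K(Y_0)\otimes\cdots\otimes\K(Y_k)\simeq\K(Y_0\times\cdots\times Y_k)\otimes\K^{\otimes k}
$$
of $G$-algebras. It is the identity in the fibres over those points where the twists of $Y_1,\dots,Y_k$ vanish.
\end{lemma}

\begin{proof}
For $y=(y_0,\dots,y_k)$, let $V(y)$ be the diagonal unitary on $l_2(G^{k+1})$ whose entry at $(x_0,\dots,x_k)$ is
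$$
\exp\Bigl(-i\sum_{j\geq1}\omega_{y_j}(1,x_0,x_j)\Bigr).
$$
Applying \eqref{coc} to the quadruples $(1,g,gx_0,gx_j)$, we find that
$$
V(y)\bigotimes_{j=0}^kU_g(\omega_{y_j})=\Bigl(U_g\bigl({\textstyle\sum_j}\omega_{y_j}\bigr)\otimes\lambda_g^{\otimes k}\Bigr)V(g^{-1}y).
$$
Conjugation by $V$ is the desired isomorphism.
\end{proof}

Fix a compact base $Y$. Give $Y\times[0,1]$ the twist $(y,t)\mapsto t\omega_y$, and set
$$
Z=\K(Y\times[0,1)).
$$
Let $C_k$ be the cone obtained from $Y\times[0,\frac1k]$ by collapsing $Y\times\{0\}$ to a point. Give it the opposite twist, $[y,t]\mapsto-t\omega_y$, and put $L_k=\K(C_k)$. Evaluation at the tip is a homomorphism $L_k\to\K$, and so it defines a class $\epsilon_k\in E^G(L_k,\mathbb C)$.

The cone $Z$ cannot be contracted in the usual way, because the twist changes along it. As in Lemma 2.1 of \cite{MT} we perform the contraction in small steps. Here each step is absorbed by a tensor factor instead of a diagonal entry. The argument is also related to the torsion objects of Tamarkin, \cite{Ta}.

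\begin{lemma}\label{steps}
$\id_Z\otimes\epsilon_k^{\otimes k}=0$ in $E^G(Z\otimes L_k^{\otimes k},Z)$ for every $k$.
\end{lemma}

\begin{proof}
For $u\in[0,1]$ and $1\leq j\leq k$, put
$$
f_j(u)=\min\bigl\{\tfrac1k,\max\{0,u-\tfrac{j-1}k\}\bigr\},
$$
so that $\sum_jf_j(u)=u$. Define $\gamma_u:Y\times[0,1]\to(Y\times[0,1])\times C_k^k$ by
$$
\gamma_u(y,t)=\bigl((y,t+u(1-t)),\,[y,(1-t)f_1(u)],\dots,[y,(1-t)f_k(u)]\bigr).
$$
This map is equivariant. The twist at $\gamma_u(y,t)$ is $t\omega_y$, and points with $t=1$ go to points with $t=1$. We therefore get a homotopy of homomorphisms
$$
\gamma_u^*:\K\bigl((Y\times[0,1))\times C_k^k\bigr)\to Z .
$$
Now $\gamma_0^*$ is evaluation at the tips, and $\gamma_1^*=0$. The conclusion follows from Lemma \ref{product}.
\end{proof}

\begin{lemma}\label{invisible}
If $P$ is compact in $E^G$, then $E^G(P,B\otimes Z)=0$ for every $G$-algebra $B$.
\end{lemma}

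\begin{proof}
For a locally closed set $O\subseteq(0,1]$, let $N(O)=P\otimes\K(Y\times O)$, where $Y\times O$ is regarded as a subset of $C_1$. The algebra $N((0,1])$ is an extension of $\bigoplus_{j\geq2}N(\{\frac1j\})$ by the direct sum of the algebras over the complementary intervals. The ideals $N((\frac1k,1])$ are the corresponding extensions of finite partial sums. Since $P$ is compact, the five lemma shows that
\begin{equation}\label{cont}
E^G_*\bigl(P,N((0,1])\bigr)=\varinjlim_kE^G_*\bigl(P,N((\tfrac1k,1])\bigr).
\end{equation}

Consider the image of $\id_P$ under the boundary map of the extension
$$
0\to N((0,1])\to P\otimes L_1\to P\otimes\K\to0 .
$$
By \eqref{cont} it comes from some $N((\frac1k,1])$, and hence it vanishes in the quotient $N((0,\frac1k])$. By naturality of the boundary map there is an $s\in E^G(P,P\otimes L_k)$ with $(\id_P\otimes\epsilon_k)s=\id_P$.

Applying $s$ a total of $k$ times, we obtain $s'\in E^G(P,P\otimes L_k^{\otimes k})$ with $(\id_P\otimes\epsilon_k^{\otimes k})s'=\id_P$. For $f\in E^G(P,B\otimes Z)$, Lemma \ref{steps} now gives
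$$
f=f(\id_P\otimes\epsilon_k^{\otimes k})s'=(\id_B\otimes\id_Z\otimes\epsilon_k^{\otimes k})(f\otimes\id)s'=0 . \qedhere
$$
\end{proof}

It remains to choose $Y$ so that $Z$ is not zero. The spectral gap for projective representations which we use for this is well known. It also underlies the obstructions to lifting properties in \cite{ISW}.

\begin{thm}\label{Ethm}
Let $G$ be a countable group with a subgroup $H$ which has property (T), and let $c$ be a non-zero class in $H^2(H,\mathbb R)$. Assume that $H$ has finite index in $G$, or that $c$ is represented by a bounded cocycle. Then there is a $G$-algebra $Z$, non-zero in $E^G$, such that $E^G_*(P,Z)=0$ for every compact object $P$. In particular, $E^G$ is not compactly generated.
\end{thm}

\begin{proof}
Since $H^2(H,\mathbb R)=\operatorname{Hom}(H_2(H,\mathbb Z),\mathbb R)$, we can scale $c$ so that it takes the value $\pi$ on some integral cycle. We denote a normalized representing cocycle by $c$ as well. Then $e^{-itc}$ is not a coboundary for any $t\in(0,1]$.

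Pull the homogeneous form of $c$ back along an $H$-equivariant retraction $G\to H$. This gives an $H$-invariant element $\omega_0\in\Omega$ with $\omega_0(1,h,hh')=c(h,h')$ for $h,h'\in H$. Under either assumption, the orbit of $\omega_0$ is relatively compact in $\Omega$.

Let $Y$ be the closure of $\{(gH,g\omega_0):g\in G\}$ in $(G/H\cup\{\infty\})\times\Omega$. It is a compact base, and the point $(H,\omega_0)$ is isolated and fixed by $H$. Let $Z$ be the twisted cone over $Y$. By Lemma \ref{invisible} it suffices to show that $K_0(Z\rtimes H)\neq0$. As an $H$-algebra, $Z$ has the direct summand $Z_0=C_0([0,1),\K)$, on which $h$ acts by $\Ad U_h(t\omega_0)$. So we need only show that $K_0(Z_0\rtimes H)\neq0$.

Let $F$ be a finite Kazhdan set for $H$. For a projective unitary representation $v$ of $H$, put
$$
\Delta(v)=\frac1{2|F|}\sum_{h\in F}(v_h+v_h^*).
$$
We claim that there is a $\kappa\in(0,1)$ with the following two properties. The spectrum of $\Delta(v)$ is contained in $[-1,\kappa]\cup\{1\}$ when $v$ is a representation. It is contained in $[-1,\kappa]$ when the multiplier of $v$ is not a coboundary.

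The first property is property (T). For the second, assume that $\langle\Delta(v)\xi,\xi\rangle$ is close to $1$ for a unit vector $\xi$. The projection $q$ onto $\mathbb C\xi$ is then almost invariant for the representation $\Ad v$ on the Hilbert--Schmidt operators. By property (T) there is an invariant self-adjoint operator at distance less than $\frac12$ from $q$. Its spectral subspace for $(\frac12,\infty)$ is a $v$-invariant line, and so the multiplier is a coboundary. This proves the claim.

Put $Z_1=C([0,1],\K)$, with the action defined by the same formula as for $Z_0$, and let $u_h$ be the canonical unitary multipliers of $Z_1\rtimes H$. The unitaries $v_h=U_h(t\omega_0)^*u_h$ commute with $Z_1$ and satisfy
$$
v_hv_{h'}=e^{-itc(h,h')}v_{hh'} .
$$
Let $e\in\K$ be a projection of rank one. Then $x=e\Delta(v)$ is a self-adjoint element of $Z_1\rtimes H$.

In an irreducible representation of $Z_1\rtimes H$ the variable $t$ acts as a scalar. Hence the claim shows that the spectrum of $x$ is contained in $[-1,\kappa]\cup\{1\}$. It also shows that the spectral projection $p\in Z_1\rtimes H$ of $x$ for $\{1\}$ vanishes where $t>0$. In particular $p\in Z_0\rtimes H$.

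Evaluation at $t=0$, together with $u_h\mapsto\lambda_h$, defines a $*$-homomorphism $Z_0\rtimes H\to\K$. It takes $p$ to $e$, and so $[p]\neq0$.
\end{proof}

\begin{remark}
Theorem \ref{Ethm} applies to every group with property (T) which has a subgroup of finite index with non-zero second real cohomology. It also applies to every countable group which contains $Sp_4(\mathbb Z)$, such as $SL_n(\mathbb Z)$ for $n\geq4$. Indeed, the class of the universal covering of $Sp_4(\mathbb R)$ is represented by a bounded cocycle. It remains non-zero in $H^2(Sp_4(\mathbb Z),\mathbb R)$ because the preimage of the lattice has property (T), cf.\ Section 1.7 of \cite{BHV}.
\end{remark}

\begin{thebibliography}{GHT}

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem[Bl]{Bl} B. Blackadar, \emph{Shape theory for $C^*$-algebras}, Math. Scand. 56 (1985).

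\bibitem[BD]{BD} U. Bunke and B. D\"unzinger, \emph{$E$-theory is compactly assembled}, arXiv:2402.18228.

\bibitem[BEL]{BEL} U. Bunke, A. Engel and M. Land, \emph{A stable $\infty$-category for equivariant $KK$-theory}, arXiv:2102.13372.

\bibitem[Ca]{Ca} J. R. Carri\'on, \emph{A Milnor exact sequence for $E$-theory}, arXiv:2608.06496.

\bibitem[CS]{CS} J. R. Carri\'on and C. Schafhauser, \emph{A topology on $E$-theory}, J. London Math. Soc. 109 (2024).

\bibitem[Ch]{Ch} J. D. Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. 136 (1998).

\bibitem[Cu]{Cu} J. Cuntz, \emph{A general construction of bivariant $K$-theories on the category of $C^*$-algebras}, Contemp. Math. 228 (1998).

\bibitem[D]{D} M. Dadarlat, \emph{On the topology of the Kasparov groups and its applications}, J. Funct. Anal. 228 (2005).

\bibitem[Ef]{Ef} A. I. Efimov, \emph{$K$-theory and localizing invariants of large categories}, arXiv:2405.12169.

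\bibitem[GHT]{GHT} E. Guentner, N. Higson and J. Trout, \emph{Equivariant $E$-theory for $C^*$-algebras}, Mem. Amer. Math. Soc. 148 (2000).

\bibitem[HLT]{HLT} T. G. Houghton-Larsen and K. Thomsen, \emph{Universal (co)homology theories}, $K$-Theory 16 (1999).

\bibitem[ISW]{ISW} A. Ioana, P. Spaas and M. Wiersma, \emph{Cohomological obstructions to lifting properties for full $C^*$-algebras of property (T) groups}, Geom. Funct. Anal. 30 (2020).

\bibitem[K]{K} G. Kasparov, \emph{Equivariant $KK$-theory and the Novikov conjecture}, Invent. Math. 91 (1988).

\bibitem[MT]{MT} V. Manuilov and K. Thomsen, \emph{The Connes--Higson construction is an isomorphism}, arXiv:math/0004181.

\bibitem[Me]{Me} R. Meyer, \emph{Equivariant Kasparov theory and generalized homomorphisms}, $K$-Theory 21 (2000).

\bibitem[MN]{MN} R. Meyer and R. Nest, \emph{The Baum--Connes conjecture via localisation of categories}, Topology 45 (2006).

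\bibitem[Ta]{Ta} D. Tamarkin, \emph{Microlocal condition for non-displaceability}, arXiv:0809.1584.

\bibitem[Th]{Th} K. Thomsen, \emph{Equivariant $KK$-theory and $C^*$-extensions}, $K$-Theory 19 (2000).

\bibitem[WY]{WY} R. Willett and G. Yu, \emph{Controlled $KK$-theory and a Milnor exact sequence}, arXiv:2011.10906.

\end{thebibliography}

\end{document}
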